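\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Generators of derived categories and algebraization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Y}{\mathfrak{Y}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Db}{\mathbf{D}^b_{\mathrm{coh}}}
\newcommand{\Dm}{\mathbf{D}^-_{\mathrm{coh}}}
\newcommand{\Pt}{\mathsf{M}}
\newcommand{\RG}{\mathrm{R}\Gamma}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\thick}{thick}
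\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\hocolim}{hocolim}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
Let $\X$ be a flat proper formal scheme over a complete noetherian local ring, or a compact complex space. We show that $\X$ comes from a proper algebraic space if and only if its category of perfect complexes has a classical generator. No restriction is imposed on the singularities. In particular, we obtain a necessary and sufficient condition for a formal deformation to be effective, and we remove both smoothness hypotheses from the algebraization theorem of To\"en and Vaqui\'e.
\end{abstract}

\maketitle

\section*{Introduction}

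Deformation theory produces formal schemes, and a basic problem is to decide which of them are algebraic. By Grothendieck's theorem \cite[5.4.5]{EGA}, a proper formal scheme is algebraic if an ample line bundle of the closed fibre extends to it. This condition is not necessary. On the other hand, the perfect complexes on any proper algebraic space are generated by a single object. This was proved for schemes by Bondal and Van den Bergh \cite[Section 3.1]{BV}, and such a generator often replaces an ample line bundle. The problem we consider is the converse: \emph{does the existence of a generator force a proper formal scheme, or a compact complex space, to be algebraic?} We prove that it does, for all flat proper formal schemes over complete noetherian local rings and for all compact complex spaces.

The suggestion that the derived category detects algebraicity is made in \cite[Remark 5.6.2]{BV}, in terms of a representability property which plays no role here. The closest earlier result is due to To\"en and Vaqui\'e \cite{TV2}: a compact complex \emph{manifold} is algebraic if its perfect complexes have a generator \emph{and} the dg endomorphism algebra $A$ of the generator is smooth. Montagnani \cite{Mo} obtained analogues for smooth rigid analytic varieties and for formal schemes, again assuming that the dg category is smooth and proper. As in \cite{TV2}, we map the given space to a moduli space of $A$-modules.

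The new input comes from Modoi's proof of Brown representability for the dual of a derived category \cite{M}, which refines an argument of Neeman \cite{NR}. Modoi deconstructs an object into a countable tower whose layers come from a fixed set. A completeness hypothesis makes the tower converge, and representability is deduced from its finite stages. We use this method, with the arrows reversed, for the diagonal of $\X$. Since the tower is countable, a Baire argument allows us to test its convergence at points. One finite stage then exhibits the moduli functor of $A$-modules as a retract of an algebraic stack. Towers of this kind also occur in \cite[Section 2]{BV} and \cite{Ro}, and our estimates are modelled on the approximation techniques of \cite{LN,NA}.

Our result does not follow from those of To\"en and Vaqui\'e, even for manifolds. Their moduli theorem \cite{TV1} needs $A$ to be of finite type, which they deduce from smoothness. If only a generator is given, the smoothness of $A$ is not known in advance, and for singular spaces it fails. To our knowledge, the converse of the generation theorem was not known in either setting.

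\section{The main results}

We first fix the terminology. For a set $\CS$ of objects in a triangulated category, $\thick(\CS)$ is the smallest triangulated subcategory which contains $\CS$ and is closed under direct summands. We say that $\CS$ \emph{generates} if $\thick(\CS)$ is the whole category. A single object with this property is a \emph{classical generator}. An object $E$ is \emph{finitely $\CS$-filtered} if there are maps
\[0=E_0\to E_1\to\cdots\to E_m=E\]
whose cones are shifts of objects of $\CS$. Such objects are closed under extensions.

Throughout, $R$ and $\X$ are as in one of the following two cases.
\begin{itemize}
\item[(F)] $(R,\m,k)$ is a complete noetherian local ring, and $\X$ is a flat proper formal scheme over $\Spf R$. That is, $\X$ is a compatible system of flat proper schemes $X_n$ over the rings $R_n=R/\m^{n+1}$.
\item[(C)] $R=\C$, and $\X$ is a compact complex space, not necessarily reduced.
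\end{itemize}
We call $\X$ \emph{algebraizable} if it is the $\m$-adic completion, respectively the analytification, of a proper algebraic space over $R$.

We denote by $\Perf(\X)\subseteq\Db(\X)\subseteq\Dm(\X)$ the derived categories of perfect complexes, and of bounded, respectively bounded above, complexes of $\OO_\X$-modules with coherent cohomology. They carry their usual dg enhancements. Tensor products and restrictions of complexes are derived. The symbols $\D^{\leq n}$ and $\D^{\geq n}$ always refer to the vanishing of ordinary cohomology.

\begin{thm}\label{main}
In both cases {\rm(F)} and {\rm(C)} the following are equivalent:
\begin{itemize}
\item[{\rm(1)}] $\X$ is algebraizable.
\item[{\rm(2)}] $\Perf(\X)$ has a classical generator.
\item[{\rm(3)}] $\Perf(\X)$ is generated by a countable set of objects.
\end{itemize}
\end{thm}

The proof occupies the next section. Here are two consequences.

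\begin{cor}\label{invariant}
Let $\X'$ be a second space of type {\rm(F)} or {\rm(C)}. Suppose that there is an exact functor $\Perf(\X')\to\Perf(\X)$ whose image generates. If $\X'$ is algebraizable, then so is $\X$. In particular, algebraizability depends only on the triangulated category $\Perf(\X)$, without its linear structure or its enhancement.
\end{cor}

\begin{proof}
The functor sends a classical generator to a classical generator.
\end{proof}

\begin{cor}\label{silting}
Let $X_0$ be a proper scheme over a field. Suppose that $\Perf(X_0)$ has a classical generator $G_0$ with $\Ext^i(G_0,G_0)=0$ for all $i>0$. Then every formal deformation $\X$ of $X_0$ as in {\rm(F)} is algebraizable.
\end{cor}

\begin{proof}
Since $\Ext^2(G_0,G_0)=0$, the complex $G_0$ lifts successively to all $X_n$ (see \cite[Section 3]{Li}), and hence to some $G\in\Perf(\X)$. By Nakayama's lemma, $A=\RHom(G,G)$ lies in degrees $\leq0$. Let $\Sigma$ be the quotient of the finite $R$-algebra $H^0(A)$ by its radical.

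For $P\in\Perf(\X)$ put $M=\RHom(G,P)$. The module $M\otimes_Rk$ is perfect over $A\otimes_Rk$, so $\RHom_A(M,\Sigma)$ is bounded. Hence the minimal resolution of $M$ is finite, and $M$ is perfect. The cone of $M\otimes_AG\to P$ is then a perfect complex which vanishes on $X_0$, so it is zero. Thus $G$ is a classical generator, and Theorem \ref{main} applies.
\end{proof}

\begin{rem}\label{torsion}
In case (F), one cannot replace (2) by the condition that some generator of $\Perf(X_0)$ extends to $\X$. Indeed, by \cite{AJPV} the derived category of complexes with quasi--coherent torsion cohomology on a noetherian formal scheme has a compact generator $T$, which is a perfect complex. By adjunction, $T|_{X_0}$ is a compact generator of $\D_{\mathrm{qc}}(X_0)$. So the weaker condition always holds. We shall use $T$ below.
\end{rem}

\section{Proof of Theorem \ref{main}}

By a \emph{power} of $\X$ we mean a finite product $\X^r$ over $R$. We use the following standard finiteness and base change properties of powers $\Y$ and $\Y'$ (see \cite{EGA,BS}).

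Ascending chains of coherent subsheaves of a coherent sheaf are stationary. The functor $\RG$ sends $\Db(\Y)$ to complexes with finitely generated total cohomology, and it preserves perfect complexes. In case (F) it commutes with reduction modulo powers of $\m$. For the projection $p:\Y\times\Y'\to\Y'$, the functor $\mathrm Rp_*$ has finite cohomological dimension and preserves $\Dm$. Moreover
\[\mathrm Rp_*(L\boxtimes P)\cong\RG(L)\otimes_RP\qquad(L\in\Dm(\Y),\ P\in\Perf(\Y')).\]

The first ingredient is a convergence criterion for countable towers. In the formal case it rests on the following substitute for Baire's theorem. We write $\kappa(\p)$ for the residue field of a prime $\p$.

\begin{lem}\label{baire}
Let $O$ be a complete noetherian local ring, and let $N\in\D(O)$ be the homotopy colimit of a sequence of bounded complexes of finitely generated modules. Let $\q$ be a prime with $N\otimes\kappa(\q)\neq0$, and let $f\notin\q$ be a non--unit. Then there is a prime $\p$ such that $f\notin\p$, $\dim O/\p=1$ and $N\otimes\kappa(\p)\neq0$.
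\end{lem}

\begin{proof}
Put $D=O/\q$. Each cohomology module of $N\otimes D$ is countably generated, so it has a free submodule with countably generated torsion quotient. Hence there is a countable multiplicative set $\Sigma\subseteq D\setminus\{0\}$, containing $f$, such that $N\otimes\Sigma^{-1}D$ has free cohomology. This complex is a non--zero sum of shifts of free modules. Thus $N\otimes\kappa(\p)\neq0$ for every prime $\p$ of $D$ disjoint from $\Sigma$.

Choose $\p$ maximal among these primes. It is not the maximal ideal, since $f\in\Sigma$. Every height one prime of $D/\p$ meets $\Sigma$, so there are only countably many of them. Their union is the maximal ideal. Countable prime avoidance holds in complete noetherian local rings \cite{SV}, so one of them is the maximal ideal.
\end{proof}

\begin{lem}\label{converge}
Let $\Y=\X^r$, and let $\CS_1,\dots,\CS_r$ be generating sets of $\Perf(\X)$. Let $F_0\to F_1\to\cdots$ be a tower in $\Db(\Y)$ such that
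\begin{equation}\label{vanish}
\colim_m\Hom(P_1\boxtimes\cdots\boxtimes P_r[i],F_m)=0
\end{equation}
for all $P_j\in\CS_j$ and all $i$. Then for every $n$ there is an $m$ such that $F_0\to F_m$ factors through an object of $\Db(\Y)\cap\D^{\leq-n}$.
\end{lem}

\begin{proof}
Arguing in one variable at a time, we get \eqref{vanish} for all $P_j\in\Perf(\X)$. Suppose that each $P_j$ is supported at one closed point, and put $P=P_1\boxtimes\cdots\boxtimes P_r$. Then $P^\vee\otimes F_m$ has finite support, and its hypercohomology is the sum of the cohomologies of its stalks. Therefore
\begin{equation}\label{stalk}
P_y^\vee\otimes\hocolim F_{m,y}=0\quad\text{for all }y\in\Y.
\end{equation}
We claim that $\hocolim F_{m,y}=0$ at every closed point $y$.

\emph{Case} (F). Let $O$ be the completion of $\OO_{\Y,y}$, and put $N=\hocolim F_{m,y}\otimes O$. Assume $N\neq0$. Then $N\otimes\kappa(\q)\neq0$ for some prime $\q$, by \cite[Lemma 2.12]{NC}.

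Let $T$ be as in Remark \ref{torsion}. The restriction of $T^{\boxtimes r}$ to the closed fibre $Y_0$ is a compact generator of $\D_{\mathrm{qc}}(Y_0)$, by \cite[Lemma 3.4.1]{BV}. Tensoring the equality $\hocolim\RHom(T^{\boxtimes r},F_m)=0$ with $k$, we obtain $\hocolim F_m|_{Y_0}=0$. So $\q$ does not contain $\m$.

Lemma \ref{baire} now gives a prime $\p\not\supseteq\m O$ with $\dim O/\p=1$ and $N\otimes\kappa(\p)\neq0$. The ring $O/(\p+\m O)$ is finite over $k$, hence $O/\p$ is finite over $R$. Let $\Spf\Lambda_j\subseteq\X$ be an affine neighbourhood of the $j$-th coordinate $x_j$ of $y$, and let $J_j$ be the kernel of $\Lambda_j\to O/\p$. Then $\Lambda_j/J_j$ is local and finite over $R$. Hence the Koszul complex on generators of $J_j$ is supported at $x_j$, and it extends by zero to some $P_j\in\Perf(\X)$. Its differentials vanish modulo $\p$, so $P_y^\vee\otimes\kappa(\p)\neq0$. This contradicts \eqref{stalk}.

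\emph{Case} (C). If the claim fails, then as before $\hocolim F_{m,y}\otimes\kappa(\q)\neq0$ for a prime $\q$ of $\OO_{\Y,y}$. Let $Z$ be a reduced, irreducible, locally closed analytic subspace whose germ at $y$ is defined by $\q$. By Baire's theorem there is a point $z\in Z$ at which all the sheaves $\CH^i(F_m|_Z)$ are free, as well as all cokernels of the transition maps between them. The transition maps of the systems of finite dimensional vector spaces
\[H^i(F_{m,y}\otimes\kappa(\q))\quad\text{and}\quad H^i(F_{m,z}\otimes\kappa(z))\]
then have the same ranks. Hence $\hocolim F_{m,z}\otimes\kappa(z)\neq0$. This contradicts \eqref{stalk} at $z$, for the Koszul complexes on generators of the maximal ideals of the coordinates of $z$. The claim is proved.

For fixed $m$, the kernels of $\CH^i(F_m)\to\CH^i(F_{m'})$ form a stationary chain. By the claim, there is an $m'$ such that $F_m\to F_{m'}$ vanishes on all cohomology sheaves. For every $t$, the map $\tau^{\leq t}F_m\to F_{m'}$ then factors through $\tau^{\leq t-1}F_{m'}$. We finish by repeating this step finitely many times.
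\end{proof}

We apply this to the diagonal. For $Q\in\Dm(\Y\times\Y)$ and $L\in\Dm(\Y)$ put $Q*L=\mathrm Rp_{2*}(Q\otimes p_1^*L)$. Thus $\OO_\Delta*L=L$, and
\[(P'\boxtimes P'')*L=\RG(P'\otimes L)\otimes_RP''\]
for perfect complexes $P'$ and $P''$.

\begin{lem}\label{diagonal}
Let $\Y=\X^r$. Let $\CS_1,\dots,\CS_{2r}$ be countable generating sets of $\Perf(\X)$, and let $\CS$ be the set of the corresponding external products. Then there is a triangle
\[K\to\OO_\Delta\to F\to K[1]\]
in $\Db(\Y\times\Y)$ with the following properties. The object $K$ is finitely $\CS$-filtered, and $\OO_\Delta\to F$ factors through an object $C$ such that $C*-$ sends $\D^{\leq t}$ to $\D^{\leq t-1}$ for all $t$.

Consequently, {\rm(3)} implies {\rm(2)} in Theorem \ref{main}.
\end{lem}

\begin{proof}
Enumerate $\CS$ and put $F_0=\OO_\Delta$. Given $F_m$, choose a map to it from a finite sum of shifts of objects of $\CS$ which is surjective on $\Hom^*(P,-)$ for the first $m+1$ objects $P$ of $\CS$. Let $F_{m+1}$ be its cone. This tower satisfies \eqref{vanish}. Apply Lemma \ref{converge}, with $n$ greater than the cohomological dimension of $p_2$, and put $F=F_m$.

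For the last statement take $r=1$. Let $G$ be the sum of the second factors of the layers of $K$. If $P$ is perfect, then $K*P\in\thick(G)$, and $F*P$ is perfect. Hence the cone of the composite
\[P\to F*P\to F*(F*P)\to\cdots\to F^{*j}*P\]
lies in $\thick(G)$. This composite factors through $C^{*j}*P$. For large $j$ it vanishes, because $\Hom(P,-)$ vanishes on $\D^{\leq t}$ for $t\ll0$. Thus $P\in\thick(G)$.
\end{proof}

For a dg algebra $\Lambda$, let $\U^{\leq0}$ be the smallest subcategory of $\D(\Lambda)$ which contains $\Lambda$ and is closed under coproducts, extensions and $[1]$. Put $\U^{\leq n}=\U^{\leq0}[-n]$. By \cite[Theorem A.1]{AJS}, the pair $(\U^{\leq0},\D^{\geq0})$ is a t--structure. We denote its truncations by $t^{\leq n}$ and $t^{\geq n}$. Note that $\U^{\leq0}\neq\D^{\leq0}$ if $\Lambda$ has cohomology in positive degrees.

From now on, $G$ is a classical generator of $\Perf(\X)$. Then so is $G^\vee$. Put
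\[A=\RHom(G,G),\qquad\CG=G\boxtimes G^\vee,\qquad B=\RHom(\CG,\CG)\simeq A\otimes_RA^{\mathrm{op}}.\]
The complex $A$ is perfect over $R$. The functor
\[\Phi=\RHom(\CG,-):\Dm(\X\times\X)\to\D(B)\]
sends $\CG$ to $B$, and $\OO_\Delta$ to the diagonal bimodule $A$. It sends $\D^{\leq t}$ to $\D^{\leq t+d}$ for a fixed $d$.

\begin{lem}\label{low}
There is an $l\geq0$ such that $\Phi(L)\in\U^{\leq0}$ for all $L\in\Dm(\X\times\X)\cap\D^{\leq-l}$.
\end{lem}

\begin{proof}
Take $K$, $F$ and $C$ from Lemma \ref{diagonal}, for $\Y=\X\times\X$ and $\CS=\{\CG^\vee\boxtimes\CG\}$. The module $\Phi(K*L)$ is a finite iterated extension of modules $\Phi(L)\otimes_RB[e]$, with shifts $e$ independent of $L$. So we can choose $l$ such that $\Phi(K*L)\in\U^{\leq0}$ whenever $L\in\D^{\leq-l}$.

Fix such an $L$, and put $L_j=C^{*j}*L\in\D^{\leq-l-j}$. Any map from $\Phi(L_j)$ to a module $N\in\D^{\geq1}$ vanishes on $\Phi(K*L_j)$. Hence it extends to $\Phi(F*L_j)$, and therefore to $\Phi(L_{j+1})$. By induction, any map $\Phi(L)\to N$ factors through $\hocolim\Phi(L_j)$, which is acyclic. Thus $\Phi(L)$ is left orthogonal to $\D^{\geq1}$.
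\end{proof}

\begin{prop}\label{approx}
For every $n$ there is a triangle $K\to\OO_\Delta\to C\to K[1]$ in $\Db(\X\times\X)$ such that $K$ is finitely $\CG$-filtered, $C\in\D^{\leq-n}$ and $\Phi(C)\in\U^{\leq-n}$.
\end{prop}

\begin{proof}
Choose $g\geq0$ with $\CG\in\D^{\leq g}$. Let $M\in\Db(\X\times\X)$ satisfy $\Phi(M)\in\U^{\leq0}$. We claim that $M\in\D^{\leq g}$, and that there is a triangle $E\to M\to M'\to E[1]$ with $E$ finitely $\CG$-filtered and $\Phi(M')\in\U^{\leq-1}$. By Lemma \ref{low} this applies to $\OO_\Delta[l]$, and the proposition follows by iteration.

Put $M_0=M$. Let $M_{i+1}$ be the cone of a map to $M_i$ from a finite sum of objects $\CG[j]$, $j\geq0$, which is surjective on $H^s\Phi$ for all $s\leq0$. Then $\hocolim\Phi(M_i)$ lies both in $\U^{\leq0}$ and in $\D^{\geq1}$, so it is zero. By Lemma \ref{converge}, some map $M\to M_i$ factors through an object $L\in\D^{\leq-l-1}$ of $\Db(\X\times\X)$. Put $M'=M_i$. The fibre $E$ of $M\to M'$ is an iterated extension of objects $\CG[j]$ with $j\geq0$.

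We have $\Phi(L)\in\U^{\leq-1}$. Hence every map from $\Phi(M')$ to a module in $\D^{\geq0}$ vanishes on $\Phi(M)$. It then factors through $\Phi(E)[1]\in\U^{\leq-1}$, so it is zero. This shows that $\Phi(M')\in\U^{\leq-1}$. Finally, for $s>g$ the map $\CH^s(M)\to\CH^s(M')$ is zero, so $\CH^s(M)$ is a quotient of $\CH^s(E)=0$.
\end{proof}

The second ingredient is a representability theorem. Let us call a dg $R$-algebra $A$ \emph{almost smooth} if for every $n$ there is a triangle of modules over $B=A\otimes_RA^{\mathrm{op}}$
\begin{equation}\label{bimod}
K_n\to A\to C_n\to K_n[1]
\end{equation}
with $K_n$ finitely $B$-filtered and $C_n\in\U^{\leq-n}$. Our algebra is almost smooth by Proposition \ref{approx}. The next two statements hold for any almost smooth $A$ which is perfect over $R$. For a commutative $R$-algebra $S$ we write $A_S=A\otimes_RS$.

\begin{lem}\label{gap}
There is an integer $\nu$ with the following property. Let $S$ be a commutative $R$-algebra, and let $E\in\D(A_S)$ satisfy $H^i(E)=0$ for $p-\nu\leq i<p$. Then there is a triangle of $A_S$-modules
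\[E'\to E\to E''\to E'[1],\qquad E'\in\D^{<p-\nu},\quad E''\in\D^{\geq p}.\]
Every such triangle is the truncation triangle $t^{<p}E\to E\to t^{\geq p}E$.
\end{lem}

\begin{proof}
Choose $a\geq1$ with $A\in\D^{\leq a}$. By \eqref{bimod} there is a $c\geq0$ such that the bimodule $A$ lies in $\U^{\leq c}$. For an $A_S$-module $M\in\D^{\leq t}$ we have $M\otimes_AB=M\otimes_SA_S\in\U^{\leq t}$. Hence $M\otimes_A-$ sends $\U^{\leq s}$ to $\U^{\leq s+t}$. In particular,
\[\D^{\leq t-c}\subseteq\U^{\leq t}\subseteq\D^{\leq t+a}\quad\text{in }\D(A_S).\]
This gives the last assertion as soon as $\nu\geq c$.

Put $K=K_{a+1}$. Let $0=K^{(0)}\to\cdots\to K^{(m)}=K$ be its filtration, with layers $B[e]$, where $|e|\leq w$. We claim:
\begin{equation}\label{window}
\text{if }H^i(E)=0\text{ for }-w\leq i\leq ma,\text{ then }t^{\geq0}t^{\leq0}E=0.
\end{equation}
Put $E_j=t^{\leq ja}E$ for $0\leq j\leq m$, and $F=t^{\geq0}E$. Then $E_{j-1}\in\D^{\leq ja}$, and $H^i(E_j)=H^i(E)$ for $i\leq ja$. Therefore, in $\D(S)$, the map $E_{j-1}\to E_j$ factors through $\tau^{\leq ja}E_j\in\D^{<-w}$. Since $F\in\D^{\geq0}$, adjunction shows that for $|e|\leq w$ every map $E_j\otimes_SA_S[e]\to F$ vanishes on $E_{j-1}\otimes_SA_S[e]$.

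We show by induction on $i$ that the natural map $E_{m-i}\otimes_AK^{(i)}\to F$ is zero. This is clear for $i=0$. If it holds for $i$, then $E_{m-i}\otimes_AK^{(i+1)}\to F$ factors through a layer $E_{m-i}\otimes_SA_S[e]$. So it vanishes on $E_{m-i-1}\otimes_AK^{(i+1)}$, as required.

For $i=m$ we find that $E_0\to F$ factors through $E_0\otimes_AC_{a+1}\in\U^{\leq-1}$. Hence this map is zero, and \eqref{window} follows.

Now suppose that $H^i(E)=0$ for $-w\leq i\leq(m+1)a$. Applying \eqref{window} to $E,E[1],\dots,E[a]$, we get $t^{\leq-1}E=t^{\leq a}E$. This module lies in $\D^{<a}$, and it has the same cohomology as $E$ in degrees $\leq a$. So it carries exactly the cohomology of $E$ below the gap. After a shift, this proves the lemma with $\nu=w+(m+1)a+c+1$.
\end{proof}

By a \emph{stack} we mean an \'etale sheaf of $\infty$-groupoids on ordinary commutative $R$-algebras. We call it \emph{algebraic} if it is a union of open substacks which are higher Artin stacks locally of finite presentation over $R$. Algebraic stacks are closed under fibre products and under passing to open substacks. A stack which is relatively algebraic over an algebraic stack is algebraic. See \cite{HAG} for these facts.

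We need two examples. The stack of perfect complexes is algebraic. For a perfect complex $Q$ over $S$, the \emph{linear stack} $S'\mapsto\mathrm{Map}_{S'}(S',Q\otimes_SS')$ is algebraic over $S$. Both statements follow from \cite[Theorem 3.6]{TV1}, applied to $R$ and to the path algebra of $\bullet\to\bullet$.

\begin{prop}\label{moduli}
Let $A$ be almost smooth and perfect over $R$, and let $b\geq0$. Let $\CM(S)$ be the $\infty$-groupoid of $A_S$-modules which are perfect over $S$, with Tor--amplitude in $[-b,b]$. Then $\CM$ is an algebraic stack.
\end{prop}

\begin{proof}
We begin with the diagonal. Fix $n\geq2b+4$. For $M,N\in\CM(S)$ put
\begin{equation}\label{Q}
Q(M,N)=\RHom_B(K_n,\RHom_S(M,N)).
\end{equation}
This is a perfect complex over $S$, and its formation commutes with base change. We have $\RHom_S(M,N)\in\D^{\geq-2b}$ and $C_n\in\U^{\leq-n}$. Therefore
\[\RHom_{A_S}(M,N)=\RHom_B(A,\RHom_S(M,N))\to Q(M,N)\]
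is an isomorphism on $H^i$ for $i\leq1$. Thus the stack of maps $M\to N$ is the linear stack of $Q(M,N)$. The equivalences form an open substack, so the diagonal of $\CM$ is relatively algebraic.

Now take $n>2b+a+\nu+1$, with $a$ and $\nu$ as in Lemma \ref{gap} and its proof. Let $m$ be the length of a filtration of $K_n$. Let $\CW_m(S)$ classify diagrams of $A_S$-modules $0=E_0\to\cdots\to E_m$, together with perfect $S$-complexes $V_j$ and equivalences $E_j/E_{j-1}\simeq V_j\otimes_SA_S$. All $E_j$ are perfect over $S$. Given $E_{m-1}$ and $V_m$, the choice of $E_m$ is the choice of an $S$-linear map $V_m[-1]\to E_{m-1}$, that is, of a point of a linear stack. By induction, $\CW_m$ is algebraic.

Let $\CW(S)$ classify points of $\CW_m(S)$ together with a fibre sequence $E'\to E_m\to E''$ of $A_S$-modules such that $E'\in\D^{<-b-\nu}$ and $E''\in\CM(S)$. These conditions are stable under base change. We claim that $\CW$ is equivalent to the open substack of $\CW_m$ where
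\[H^i(E_m\otimes_S\kappa)=0\quad\text{for }-b-\nu\leq i<-b\text{ and for }i>b,\]
for all residue fields $\kappa$ of $S$. It certainly maps to this substack. Conversely, over this substack the underlying complex of $E_m$ is locally a direct sum of two finite free complexes, one in degrees $<-b-\nu$ and one in degrees $[-b,b]$. Lemma \ref{gap} provides the required fibre sequence. It also identifies this sequence with a truncation sequence, so the space of choices is contractible. Hence $\CW$ is algebraic.

Define $\rho:\CW\to\CM$ by retaining $E''$. It has a section $\sigma$, which sends $M$ to the filtered module $M\otimes_AK_n$ with the fibre sequence
\[M\otimes_AC_n[-1]\to M\otimes_AK_n\to M.\]
Indeed, the layers are $M[e]\otimes_SA_S$, and the first term lies in $\D^{\leq b-n+a+1}$.

By the first part of the proof, $\CW\times_\CM\CW$ is algebraic. Finally, $\CM$ is the fibre product of the two morphisms
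\[(\mathrm{id},\mathrm{id}),\ (\sigma\rho,\mathrm{id}):\CW\to\CW\times_\CM\CW,\]
as one sees on the fibres over $\CM$. So $\CM$ is algebraic.
\end{proof}

We return to $A=\RHom(G,G)$, with the triangles \eqref{bimod} coming from Proposition \ref{approx}. Choose $b$ such that $G$ is locally a complex of finite free modules in degrees $[-b,b]$. For $M\in\CM(S)$ and $P\in\Perf(\X)$ put
\[M(P)=\RHom_A(\RHom(G,P),M).\]
This is a perfect complex over $S$. A \emph{pointed module} is an $M\in\CM(S)$ together with an equivalence $S\simeq M(\OO_\X)$. Pointed modules form an algebraic stack.

Call a pair $(M,N)$ of pointed modules over a field $\kappa$ \emph{good} if $\Ext^i(M,N)=0$ for $i<0$ and the map
\[\Hom(M,N)\to\Hom(M(\OO_\X),N(\OO_\X))=\kappa\]
is injective. Let $\Pt$ be the stack of those pointed modules $M$ for which $(M,M)$ is good over every residue field.

\begin{lem}\label{space}
The stack $\Pt$ is an algebraic space locally of finite type over $R$. The good pairs form an open subspace $\Omega\subseteq\Pt\times_R\Pt$. The good pairs which admit a pointed map $M\to N$ form a closed subspace $Z\subseteq\Omega$, and the diagonal of $\Pt$ is an open immersion into $Z$.
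\end{lem}

\begin{proof}
For large $n$, the map $\OO_{\X\times\X}\to\OO_\Delta$ lifts to the complex $K$ of Proposition \ref{approx}. Hence, for pointed modules, the map
\[\RHom_{A_S}(M,N)\to\RHom_S(M(\OO_\X),N(\OO_\X))=S\]
factors through the complex $Q(M,N)$ of \eqref{Q}. Let $Q'$ be the cone of $Q(M,N)\to S$. It is perfect and has a canonical section $\delta:S\to Q'$.

The pair is good over $\kappa$ exactly when $Q'\otimes\kappa\in\D^{\geq0}$. This is an open condition. In particular $\Pt$ is an algebraic stack. On the good locus, $Q'$ is locally a complex of free modules in degrees $\geq0$. The space of pointed maps $M\to N$ is the space of null--homotopies of $\delta$. On the good locus it is therefore empty or contractible, and it is represented by the zero scheme of $\delta$. On this scheme, the universal pointed map is an equivalence over an open subscheme.

If $M\simeq N$ belongs to $\Pt$, then $(M,N)$ is good. So $\Pt$ is a sheaf of sets, and its diagonal is an immersion as described. Since it has a smooth cover by a scheme, it is an algebraic space \cite[Tag 04S6]{St}.
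\end{proof}

The space $\Pt$ need not be separated. The next lemma allows us to find a proper subspace of it.

\begin{lem}\label{closed}
Let $R$ be as in {\rm(F)}. Let $X'$ be a quasi--separated algebraic space of finite type over $R$ whose closed fibre $X'_0$ is proper. Then the points which specialize to $X'_0$ form an open subspace $X$, and $X$ is universally closed over $R$.
\end{lem}

\begin{proof}
There is a finite surjection $Y\to X'$ from a scheme \cite[Tag 09YC]{St}. We may assume that $Y$ is a disjoint union of integral schemes, and we apply the construction of Chow's lemma to each of them.

So let $Y$ be integral, with a finite cover by non--empty affine opens $U_i$, and let $P_i$ be a projective closure of $U_i$ over $R$. Let $P$ be the closure of $\bigcap U_i$ in $\prod P_i$, and let $Y'$ be its closure in $Y\times_RP$. Then $Y'\to Y$ is proper and surjective. The part of $Y'$ over $U_i$ is $U_i\times_{P_i}P$, so $Y'\to P$ is a local isomorphism. Taking disjoint unions, we obtain a proper surjection $Y'\to X'$ and an \'etale map from $Y'$ to a projective $R$-scheme $P$.

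The closed fibre $Y'_0$ is proper, so $Y'_0\to P_0$ is finite \'etale. Since $R$ is complete, it extends to a finite \'etale map $P'\to P$. The \'etale $P'$-scheme $Y'\times_PP'$ has a tautological section over $P'_0=Y'_0$. By proper base change for sheaves of sets, this section extends to $P'$. (For these two facts see \cite[Expos\'e XII, Section 5]{SGA4}.)

We get an \'etale map $P'\to Y'$ whose image contains $Y'_0$. The image is open, and every point of $P'$ specializes to $P'_0$. Hence the image is exactly the set of points of $Y'$ which specialize to $Y'_0$. As $Y'\to X'$ is closed and surjective, this set is the preimage of $X$, and $X$ is open. The proper $R$-scheme $P'$ surjects onto $X$, so $X$ is universally closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\X$ comes from a proper algebraic space $X$. Then $\Perf(\X)\simeq\Perf(X)$ by formal or analytic GAGA (see \cite{H}), and $\Perf(X)$ has a classical generator by \cite{BV} and \cite[Tag 09IY]{St}. So (1) implies (2). By Lemma \ref{diagonal}, (2) and (3) are equivalent. It remains to deduce (1) from (2). We use the space $\Pt$ constructed above.

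\emph{Case} (F). The complex $T$ of Remark \ref{torsion} lies in $\thick(G)$. Hence $G|_{X_0}$ is a compact generator of $\D_{\mathrm{qc}}(X_0)$. This property passes to the nilpotent thickenings $X_n$ and to affine base changes. So for every $R_n$-algebra $S$ we have an equivalence
\[\RHom(G_S,-):\D_{\mathrm{qc}}(X_S)\xrightarrow{\ \sim\ }\D(A_S),\qquad X_S=X_n\otimes_{R_n}S,\]
compatible with base change. Under it, $M(\OO_\X)$ corresponds to $\RG(X_S,M)$.

To a section $x:\Spec S\to X_S$ we attach the sheaf $x_*\OO$, pointed by $1$. Over a field, any pair of such sheaves is good, and any pointed map between them is an isomorphism. We obtain compatible morphisms
\[j_n:X_n\to\Pt\otimes_RR_n.\]
They are monomorphisms, because $x$ is determined by the quotient $\OO_{X_S}\to x_*\OO$.

We show that $j_n$ is smooth. Let $S'\to S$ be a surjection of artinian local $R_n$-algebras with square zero kernel $J$. Let $M'\in\Pt(S')$ restrict to $x_*\OO$. On $X_{S'}$, the complex $M'$ is an extension of $x_*\OO$ by $x_*J$. So it is a sheaf supported at one closed point. Its module of global sections is freely generated over $S'$ by the given section. Hence $M'$ is the structure sheaf of a closed subscheme which maps isomorphically to $\Spec S'$, that is, of a lift of $x$.

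Thus each $j_n$ is a smooth monomorphism, hence an open immersion. Choose a quasi--compact open subspace $X'\subseteq\Pt$ whose closed fibre is $j_0(X_0)$. It is quasi--separated, since its diagonal is an immersion of locally noetherian spaces. Let $X\subseteq X'$ be given by Lemma \ref{closed}. The maps $j_n$ identify $\X$ with the completion of $X$.

It remains to see that $X$ is separated. With the notation of Lemma \ref{space}, the open subspace $\Omega'=\Omega\setminus(Z\setminus\Delta)$ contains $X_0\times X_0$, and the diagonal is a closed immersion into $\Omega'$. Since $X\times_RX$ is universally closed over $R$, each of its points specializes to $X_0\times X_0$. Therefore $X\times_RX\subseteq\Omega'$. So $X$ is separated, and hence proper.

\emph{Case} (C). Let $U\subseteq\X$ be a Stein open set on which $G$ is a finite free complex in degrees $[-b,b]$. Then $\RHom(G|_U,\OO_U)$ is a pointed module over the ring $\OO(U)$. Its fibre at $x\in U$ is $M_x=\RHom(G,\kappa(x))$.

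We have $\RHom_\C(M_x,M_x)=\Phi(\kappa(x,x))$. With $K$ as in Proposition \ref{approx}, it follows that $Q(M_x,M_x)=\RHom(K,\kappa(x,x))$. In degrees $\leq0$ this complex has the same cohomology as $\RHom(\OO_\Delta,\kappa(x,x))$, namely $\C$ in degree zero. So $(M_x,M_x)$ is good. After shrinking $U$ around $x$ we get a morphism $\Spec\OO(U)\to\Pt$.

The diagonal of $\Pt$ is an immersion, so $\Pt$ has an analytification $\Pt^{\mathrm{an}}$, possibly non--Hausdorff. The local rings of $\X$ are strictly henselian. Hence our morphisms lift locally to affine \'etale charts of $\Pt$, and they define holomorphic maps $U\to\Pt^{\mathrm{an}}$. These glue to a map $j:\X\to\Pt^{\mathrm{an}}$. It is injective: if $P$ is the Koszul complex at $x$, then $M_y(P)\neq0$ exactly for $y=x$.

Let $Y$ be an irreducible component of $\X_{\mathrm{red}}$. Take the reduced Zariski closure of $j(Y)$ in a quasi--compact open subspace of $\Pt$ containing $j(\X)$. It is irreducible, and it has a dense affine open subscheme $V$. The coordinate functions of $V$ are rational functions on this closure. They pull back to meromorphic functions on $Y$ which separate the points of the dense open set $Y\cap j^{-1}(V)$. So $Y$ has $\dim Y$ algebraically independent meromorphic functions.

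Thus $\X$ is a Moishezon space. By Artin's theorem \cite[Theorem 7.3]{A}, every Moishezon space is the analytification of a proper algebraic space.
\end{proof}

\begin{rem}
In case (F), flatness is used in the K\"unneth and base change formulas, and to ensure that $A$ is perfect over $R$. We make no claim about non--flat formal schemes or about non--noetherian base rings.
\end{rem}

\end{document}
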